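\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\be}{\bar\eta}
\newcommand{\N}{\mathcal{N}}
\newcommand{\en}[1]{\big[\hskip-2.2pt\big[#1\big]\hskip-2.2pt\big]}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\begin{document}

\title[Moderate deviations for a tagged particle]
{Moderate deviation principle for a tagged particle in the exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_t$ be the position of a tagged particle in a finite range simple
exclusion process on $\Z^d$, $d\ge2$, in equilibrium, and let $v$ be its mean
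velocity. We prove that the family
$$
\Big(\frac{X_{ut}-v\,ut}{t^\kappa}\Big)_{0\le u\le1},\qquad t\to\infty,
$$
obeys the moderate deviation principle with a Gaussian rate function for every
$\kappa\in(\frac12,1)$. No symmetry of the jumps is assumed, and the planar
case with a drift is included. For $d\ge3$, any scale between $\sqrt t$ and $t$
may replace $t^\kappa$. Following Guillin and Liptser, we split the position
into a martingale and an exponentially negligible corrector. There is no
spectral gap, so the Poisson equation is solved only up to an error, which is
the sum of a forward and a backward martingale with small brackets. The
construction rests on a Liouville theorem and, in the plane, on an explicit
multiscale corrector.
\end{abstract}
\maketitle

\section{Introduction}\label{sec-1}

This paper deals with the moderate deviation principle (MDP) for the family
\begin{equation}\label{Y}
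Y^t_u=\frac{X_{ut}-v\,ut}{a_t},\quad 0\le u\le1,\qquad \sqrt t\ll a_t\ll t,
\end{equation}
where $X_t$ is the position of a tagged particle in the simple exclusion
process on $\Z^d$, $d\ge2$. Each particle attempts to jump by $z$ at rate
$p(z)$, and the attempt fails if the target site is occupied. At time zero the
tagged particle is at the origin and the other sites are occupied independently
with probability $\rho$. With $m=\sum_zzp(z)$, one has $X_t/t\to v=(1-\rho)m$
(Saada \cite{Sa}).

The central limit theorem for $X_t$ is due to Kipnis and Varadhan \cite{KV} for
symmetric $p$, to Varadhan \cite{V95} for $m=0$, and to Sethuraman, Varadhan and
Yau \cite{SVY} for $m\ne0$, $d\ge3$. For $m\ne0$, $d=2$, Sethuraman \cite{Se}
obtained upper and lower bounds of order $t$ for the variance.

Less is known about deviations. The results on a single tagged particle that we
know of concern nearest neighbour jumps on $\Z$, where the position can be read
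off from the current; see Sethuraman and Varadhan \cite{SV} for large and Xue
and Zhao \cite{XZ} for moderate deviations. Quastel, Rezakhanlou and Varadhan
\cite{QRV} treat large deviations of the empirical measure of all trajectories,
and Gao and Quastel \cite{GQ} moderate deviations of the density. We know of no
MDP for \eqref{Y} with $d\ge2$.

We prove this MDP for every irreducible finite range $p$ (Theorem
\ref{th-mdp}). For $d\ge3$ it holds on the whole range $\sqrt t\ll a_t\ll t$.
For $d=2$ it holds up to a logarithmic factor below $t$, and so for all
$a_t=t^\kappa$, $\frac12<\kappa<1$. The remaining logarithmic window in the
plane and the case $d=1$ are not treated.

The plan of the proof comes from Guillin and Liptser \cite{GL}, who study
additive functionals of ergodic diffusions. Let $\zeta_t$ be the configuration
seen from the tagged particle and $L$ its generator. Then $X_t-vt$ is a
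martingale plus $\int_0^tV(\zeta_s)ds$, where $V$ is the centered local drift.
A solution of the Poisson equation $LU=-V$ would give
$$
X_t-vt=\underbrace{U(\zeta_0)-U(\zeta_t)}_{\rm corrector}
+\underbrace{M_t}_{\rm martingale}.
$$
As in \cite{GL}, the MDP would then follow by Puhalskii's method of stochastic
exponentials \cite{Pu} from two estimates, valid for some matrix $\Sigma$ and
all $\delta>0$:
\begin{align*}
&\frac t{a_t^2}\log P\big(|U(\zeta_0)-U(\zeta_t)|>\delta a_t\big)\to-\infty,\\
&\frac t{a_t^2}\log P\big(|\langle M\rangle_t-t\Sigma|>\delta t\big)\to-\infty.
\end{align*}

In \cite{GL} these estimates come from a Lyapunov function and from pointwise
bounds on $U$. Neither is available here. The process $\zeta_t$ has no spectral
gap, so the Laplace transform approach of Wu \cite{Wu95} does not apply either.
The plane with $m\ne0$ is the hardest case. There $V$ has infinite $H_{-1}$
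norm and the graded sector estimates of \cite{SVY} are not available; the
planar process itself is superdiffusive (Yau \cite{Yau}, Moulard \cite{Mo}).

We therefore allow an error in the Poisson equation, provided that it is the
divergence of a small form. By the decomposition of Lyons and Zheng \cite{LZ}
(see also Wu \cite{Wu99}), the time integral of a divergence is the sum of a
forward and a backward martingale. The exponential supermartingale bound of
\cite{GL} applies to each of them. Two steps produce such an error.

First, we reduce $V$ to the divergence of a fixed local form (Theorem
\ref{th-red}). In the plane, the tagged particle moves at velocity $\rho m$
relative to the density fluctuations, an effect that also lies behind the
variance bound in \cite{Se}. We use it to build a corrector, linear in the
occupation variables, from pieces which are slightly elongated in the direction
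of $m$. The resulting quadratic terms are handled by a multiscale replacement in
the manner of Gon\c calves and Jara \cite{GJ}, with the flows of Jara and
Menezes \cite{JM}.

Second, we show that every local divergence is close to the range of $L$
(Theorem \ref{th-fd}). Statements of this type, and their proof by duality with
closed forms, go back to Varadhan \cite{V93}, Quastel \cite{Q}, and Landim and
Yau \cite{LY}. Our proof uses no sector condition. From a harmonic closed form
we build a harmonic function of \emph{two} tagged particles which grows
sublinearly in their distance, and we show that this forces the form to vanish.
The use of sublinearity on average together with the invariance of counting
measure is familiar from doubly stochastic random environments; see Kozma and
T\'oth \cite{KT}.

Section \ref{sec-2} fixes the notation and gives a criterion for the MDP.
Section \ref{sec-3} states the results, and Section \ref{sec-4} proves them.
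Section \ref{sec-5} contains two applications. The exponential estimates are
collected in Appendix \ref{sec-A}.

\section{Preliminaries}\label{sec-2}

Throughout, $d\ge2$, $0<\rho<1$, and $p$ is a finitely supported probability on
$\Z^d\setminus\{0\}$ such that $\mathsf S=\{z:p(z)+p(-z)>0\}$ generates $\Z^d$.
We put $p^*(z)=p(-z)$. The sign $\lesssim$ hides a constant that may depend on
the objects fixed in an argument, but not on $t$ or on running indices.

\medskip
- $\Omega=\{\eta\in\{0,1\}^{\Z^d}:\eta_0=1\}$, and $\be_x=\eta_x-\rho$. The
measure $\nu$ on $\Omega$ is Bernoulli with density $\rho$ off the origin.
Expectations of functions on $\Omega$ refer to $\nu$. A function is
\emph{local} if it depends on finitely many coordinates.

\smallskip
- $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ interchanged. We write
$\sigma_{xy}\eta=\eta^{xy}$ for $x,y\ne0$, and
$\tau_z\eta=\eta^{0z}(z+\cdot)$. These maps preserve $\nu$. If
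$y-x\in\mathsf S$, we call $\sigma_{xy}$ an \emph{edge swap}.

\smallskip
- A \emph{move} is a pair $b=(x,y)$ with $y\ne0$, $y-x\in\mathsf S$. It is
located at $x$, and it is allowed when $\chi_b=\eta_x(1-\eta_y)$ equals one.
For $x\ne0$, put $T_b=\sigma_{xy}$ and $\bar b=(y,x)$. For $x=0$, put
$T_b=\tau_y$ and $\bar b=(0,-y)$. Also $c_b=p(y-x)\chi_b$ and
$s_b=\frac12(p(y-x)+p(x-y))$.

\smallskip
- $\nabla_bf=\chi_b\,(f\circ T_b-f)$ and $Lf=\sum_bc_b\nabla_bf$. Under $P$, the
environment $\zeta_s$ is a stationary Markov process with generator $L$ and law
$\nu$. Its time reversal makes the reversed moves and has the generator $L^*$
built from $p^*$ (see \cite{Li}, Section III.4, and \cite{KLO}, Chapter 6).

\smallskip
- A \emph{form} is a family $g=(g_b)$ of functions with $g_b=0$ on
$\{\chi_b=0\}$ and $g_{\bar b}\circ T_b=-g_b$ on $\{\chi_b=1\}$. It is
\emph{local} if all $g_b$ are local and finitely many are nonzero. Examples are
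$\nabla f$ for local $f$, and the $\R^d$-valued form $\pi$ with
$\pi_b=y\chi_b$ for $b=(0,y)$ and $\pi_b=0$ for the other moves.

\smallskip
- $\langle g,k\rangle=\sum_bs_bE[g_bk_b]=\sum_bE[c_bg_bk_b]$, with norm $\|g\|$.
For a local form, $\dv g=\sum_bs_bg_b$, so that
$E[f\dv g]=-\frac12\langle\nabla f,g\rangle$.

\smallskip
- $M^g_s$ is the compensated sum of $g_b(\zeta_{r-})$ over the moves made at
times $r\le s$. It is defined whenever $\|g\|<\infty$, and
$E(M^g_s)^2=s\|g\|^2$.

\smallskip
- $F_w=\sum_{x\ne0}w(x)\be_x$, and $\|w\|_q$ is the $\ell^q$ norm of $w$.

\smallskip
- For a scale $a_t\ge\sqrt t$, we write $\theta=a_t/t$ and $\beta=a_t^2/t\ge1$.
The integer $J$ is defined by $t\le2^J<2t$.

\medskip
Two neighbours $z,z'\in\mathsf S$ of the origin with $z+z'\ne0$ have the common
neighbour $z+z'$, and $z$, $-z$ can be linked through a third element of
$\mathsf S$. So any $x,y\ne0$ are joined by a self-avoiding path with steps in
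$\mathsf S$ which misses the origin and has length $\lesssim|x-y|$. Hence
\begin{equation}\label{swap}
\begin{gathered}
\text{$\sigma_{xy}$ is a product of $\lesssim|x-y|$ edge swaps along this path,}\\
\text{each edge being used at most twice.}
\end{gathered}
\end{equation}

Let $\widehat M^g$ be the analogue of $M^g$ for the process reversed on $[0,t]$.
For local $f$ and $g$, and $s\le t$,
\begin{align}
-\int_0^sLf(\zeta_r)dr&=f(\zeta_0)-f(\zeta_s)+M_s^{\nabla f},\label{dyn}\\
-2\int_0^s\dv g(\zeta_r)dr&=M^g_s+\widehat M^g_t-\widehat M^g_{t-s}.\label{fb}
\end{align}
In \eqref{fb}, the two sums over jumps cancel by antisymmetry and the two
compensators add up.

We measure random variables by
$$
\en Y=\sup\big\{\widetilde E|Y|:\ H(\widetilde P\,|\,P)\le\beta\big\},
$$
where $H$ is relative entropy. For a function $F$ and a local form $k$, put
$$
\|F\|_*^2=\frac1t\en{\textstyle\int_0^tF^2(\zeta_s)ds},\qquad
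\N(k)=\Big\|\Big(\sum_bk_b^2\Big)^{1/2}\Big\|_*+\theta\sup_{b,\eta}|k_b(\eta)|.
$$
All three quantities depend on $t$ and satisfy the triangle inequality. Clearly
$E|Y|\le\en Y$. Theorem \ref{th-A1} converts a bound on $\en Y$ into an
exponential tail bound.

For a positive definite matrix $\Sigma$, let
$$
I_\Sigma(y)=\frac12\int_0^1\dot y_u\cdot\Sigma^{-1}\dot y_u\,du
$$
if $y$ is absolutely continuous with $y_0=0$, and $I_\Sigma(y)=\infty$
otherwise. A family $Y^t$ \emph{obeys the MDP with matrix} $\Sigma$ if, for
every Borel set $B$ of the Skorokhod space $D([0,1],\R^d)$, the lower and upper
limits of $\beta^{-1}\log P(Y^t\in B)$ lie between $-\inf_{B^\circ}I_\Sigma$ and
$-\inf_{\bar B}I_\Sigma$.

The following criterion is the scheme of \cite{GL} with an approximate
corrector.

\begin{theorem}\label{th-crit}
Let $\theta\to0$ and $\beta\to\infty$. Suppose that for each $\varepsilon>0$
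there is an $\R^d$-valued local form $g^\varepsilon$ such that, with
$\Gamma_\varepsilon=\sum_bc_b\,g_b^\varepsilon\otimes g_b^\varepsilon$ and
$\Sigma_\varepsilon=E\Gamma_\varepsilon$,

\smallskip
{\rm(i)} $\varlimsup\limits_{t\to\infty}a_t^{-1}
\en{\sup_{s\le t}|X_s-vs-M_s^{g^\varepsilon}|}\le\varepsilon$;

\smallskip
{\rm(ii)} $\lim\limits_{t\to\infty}t^{-1}\en{\sup_{s\le t}
|\int_0^s(\Gamma_\varepsilon(\zeta_r)-\Sigma_\varepsilon)dr|}=0$;

\smallskip
{\rm(iii)} $\Sigma_\varepsilon$ converges, as $\varepsilon\to0$, to a positive
definite matrix $\Sigma$.

\smallskip\noindent
Then $Y^t$ obeys the MDP with matrix $\Sigma$.
\end{theorem}

\begin{proof}
Fix a small $\varepsilon$ and write $g=g^\varepsilon$, $M=M^g$. For a step
function $\lambda:[0,1]\to\R^d$, let $\Xi=\theta\int_0^t\lambda_{s/t}\cdot dM_s$.
The stochastic exponential $e^{\Xi-C}$ has mean one, where
\begin{align*}
C&=\int_0^t\sum_bc_b\big(e^{\theta\lambda_{s/t}\cdot g_b}-1
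-\theta\lambda_{s/t}\cdot g_b\big)(\zeta_s)\,ds\\
&=\frac{\theta^2}2\int_0^t\lambda_{s/t}\cdot\Gamma_\varepsilon(\zeta_s)
\lambda_{s/t}\,ds+O(\theta\beta).
\end{align*}
Here $|C|\lesssim\beta$. The same formula for $2\lambda$ gives
$Ee^{2(\Xi-C)}\le e^{O(\beta)}$. Put
$\Lambda=\frac12\int_0^1\lambda_u\cdot\Sigma_\varepsilon\lambda_u\,du$. By (ii)
and Theorem \ref{th-A1}, for all $\delta,K$ the event
$\{|C/\beta-\Lambda|>\delta\}$ eventually has probability at most $e^{-K\beta}$.
By the Cauchy--Schwarz inequality it contributes negligibly, and
$\beta^{-1}\log Ee^\Xi\to\Lambda$. The G\"artner--Ellis theorem now gives the
finite-dimensional MDP for $(M_{ut}/a_t)_{u\le1}$.

Doob's inequality for stochastic exponentials also gives, for fixed
$\delta,h>0$ and large $t$,
$$
P\Big(\sup_{r\le s\le r+ht}|M_s-M_r|>\delta a_t\Big)
\le2d\,e^{-c\delta^2\beta/h}.
$$
So the family is exponentially tight, with a continuous modulus. It therefore
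obeys the MDP with matrix $\Sigma_\varepsilon$ (see \cite{Pu}, or \cite{FK},
Chapter 4).

By (i) and Theorem \ref{th-A1}, for $\delta\ge2\varepsilon$ and large $t$,
$$
P\Big(\sup_{u\le1}|Y_u^t-M_{ut}/a_t|>\delta\Big)
\le e^{-\beta\delta/(2\varepsilon)}.
$$
By (iii), $I_{\Sigma_\varepsilon}=(1+o(1))I_\Sigma$ uniformly as
$\varepsilon\to0$. Apply the bounds for $M$ to $\delta$-neighbourhoods of closed
sets and to balls of radius $\delta$. Let $\varepsilon\to0$, and then
$\delta\to0$, using that $I_\Sigma$ has compact level sets.
\end{proof}

\section{Main results}\label{sec-3}

\subsection{The deviation principle}

A scale is called \emph{admissible} if it satisfies

\medskip
$\mathbf{(A)}$ \ $a_t\ge\sqrt t$ and
$$
a_t=\begin{cases}
o(t),&d\ge3,\\
o\big(t/\sqrt{\log t}\,\big),&d=2,\ m=0,\\
o\big(t/\log^6t\big),&d=2,\ m\ne0.
\end{cases}
$$
In particular, $a_t=t^\kappa$ is admissible for $\frac12\le\kappa<1$.

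\begin{theorem}\label{th-mdp}
There is a positive definite matrix $\Sigma=\Sigma(p,\rho)$ such that, for every
admissible scale with $a_t/\sqrt t\to\infty$, the family \eqref{Y} obeys the MDP
with matrix $\Sigma$.
\end{theorem}

\begin{remark}
The proof gives (i) and (ii) of Theorem \ref{th-crit} for $a_t=\sqrt t$ as well.
So $\Sigma$ is the self-diffusion matrix of \cite{KV}, \cite{V95}, \cite{SVY} in
the cases treated there. The power $6$ in $\mathbf{(A)}$ has not been optimized.
\end{remark}

For $d\ge3$, the theorem also determines the probabilities of large deviations
near the mean, to leading order.

\begin{corollary}
For $d\ge3$ and $\lambda\in\R^d\setminus\{0\}$,
$$
\lim_{x\downarrow0}\varlimsup_{t\to\infty}\Big|\frac1{x^2t}
\log P\big(\lambda\cdot(X_t-vt)>xt\big)
+\frac1{2\lambda\cdot\Sigma\lambda}\Big|=0.
$$
\end{corollary}

Indeed, a failure along $x_n\downarrow0$ and $t_n\uparrow\infty$, chosen with
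$x_n^2t_n\to\infty$, would contradict Theorem \ref{th-mdp} for a scale with
$a_{t_n}=x_nt_n$.

\subsection{The corrector}

Theorem \ref{th-mdp} is derived from the next two results.

\begin{theorem}\label{th-red}
For each $\varepsilon>0$ there are an $\R^d$-valued local function $\varphi$ and
an $\R^d$-valued local form $k$ such that, for every admissible scale,
$$
\varlimsup_{t\to\infty}\frac1{a_t}\en{\textstyle\sup_{s\le t}\big|X_s-vs
-M_s^{\pi+\nabla\varphi}-\int_0^s\dv k(\zeta_r)dr\big|}\le\varepsilon.
$$
\end{theorem}

\begin{theorem}\label{th-fd}
For each local form $k$ and each $\varepsilon>0$, there are a local function $f$
and a local form $k'$ with
$$
\dv k=-Lf+\dv k',\qquad\|k'\|\le\varepsilon.
$$
\end{theorem}

\subsection{Examples}

\begin{example}
For symmetric nearest neighbour jumps, $v=0$. For all $d\ge2$,
$\frac12<\kappa<1$ and $\lambda\ne0$,
\begin{equation}\label{tail}
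\log P\big(\lambda\cdot(X_t-vt)>t^\kappa\big)\sim
-\frac{t^{2\kappa-1}}{2\lambda\cdot\Sigma\lambda}.
\end{equation}
\end{example}

\begin{example}
Let $d=2$ and $p(e_1)=p(e_2)=\frac12$, so that particles jump only up and to the
right. Then $v=\frac{1-\rho}2(e_1+e_2)$. The asymptotics \eqref{tail} holds for
the same $\kappa$ and in every direction $\lambda$, including that of the drift.
\end{example}

\section{Proofs of the theorems from Section \ref{sec-3}}\label{sec-4}

\subsection{The proof of Theorem \ref{th-mdp}}

We check the conditions of Theorem \ref{th-crit}.

\step{Step 1. Conditions (i) and (ii).}
Take $\varphi$ and $k$ from Theorem \ref{th-red}. Apply Theorem \ref{th-fd} to
each component of $k$, and put $g^\varepsilon=\pi+\nabla(\varphi+f)$. By
\eqref{dyn},
$$
\int_0^s\dv k(\zeta_r)dr=M_s^{\nabla f}+f(\zeta_0)-f(\zeta_s)
+\int_0^s\dv k'(\zeta_r)dr.
$$
The corrector $f$ is bounded. By Theorem \ref{th-A3}, applied to
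$\sum_b(k'_b)^2$ minus its mean, $\varlimsup_t\N(k')\le C\|k'\|$, where $C$
depends only on $p$. Theorem \ref{th-A1} then gives (i), after multiplying
$\varepsilon$ by a constant. Condition (ii) is a special case of Theorem
\ref{th-A3}. The forms $g^\varepsilon$ do not depend on the scale.

\step{Step 2. Convergence of $\Sigma_\varepsilon$.}
Use the scale $a_t=\sqrt t$. Let $g$ be a component of
$g^\varepsilon-g^{\varepsilon'}$. The martingale $M^g$ has bounded jumps, and
$\langle M^g\rangle_t/t\to\|g\|^2$ in $L^1$ by Theorem \ref{th-A3}. So
$M^g_t/\sqrt t$ is asymptotically centered normal with variance $\|g\|^2$. By
(i), $\varlimsup E|M^g_t|/\sqrt t\le\varepsilon+\varepsilon'$. Hence
$\|g\|\le2(\varepsilon+\varepsilon')$, and $\Sigma_\varepsilon$ converges to
some $\Sigma$.

\step{Step 3. Positivity of $\Sigma$.}
We use a moving hole, as in \cite{KV} and \cite{Sp}. For $e\in\mathsf S$, the map
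$T=\sigma_{e,-e}\circ\tau_e$ preserves both $\nu$ and the set $\{\eta_e=0\}$. So,
for any local real $f$,
$$
(1-\rho)\,\lambda\cdot e=E\big[(1-\eta_e)(\lambda\cdot e+f\circ T-f)\big].
$$
By \eqref{swap}, $\lambda\cdot e+f\circ T-f$ is the sum of the form
$\lambda\cdot\pi+\nabla f$ along a bounded number of moves. Thus
$|\lambda\cdot e|\le C\|\lambda\cdot\pi+\nabla f\|$, with $C$ independent of $f$.
Since $\mathsf S$ spans $\R^d$, we get
$\lambda\cdot\Sigma_\varepsilon\lambda\ge c|\lambda|^2$ uniformly in
$\varepsilon$. \qed

\subsection{The proof of Theorem \ref{th-red}}

The block averages $A_y^\ell$ used below are defined in Appendix \ref{sec-A}.

\step{Step 1. Reduction to one occupation variable.}
We have $X_s-vs=M_s^\pi+\int_0^sV(\zeta_r)dr$ with $V=-\sum_zzp(z)\be_z$. Fix
$e\in\mathsf S$. By Theorem \ref{th-A2}, $V=-m\be_e+\dv k^\circ$ for a local form
$k^\circ$. If $m=0$, this proves the theorem. Let $m\ne0$.

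On a unit time interval, the process under the supremum changes by at most a
constant times one plus the number of moves made from a fixed finite set. This
number is dominated by a Poisson variable. By \eqref{ent}, the maximal change
over all unit intervals has norm $\en{\cdot}\lesssim\beta+\log t=o(a_t)$. So we
need only consider integer times $n\le t$.

We shall obtain an identity
\begin{equation}\label{dec}
\be_e=-\sum_{j<J}L\varphi_j+\sum_{i\in\mathcal I_t}\dv k_i+r_t.
\end{equation}
The local functions $\varphi_j$ and the local forms $k_i$ will not depend on $t$
or on the scale, and the finite index sets $\mathcal I_t$ will increase with
$t$. We shall also prove:

\smallskip
(a) $\N(\nabla\varphi_j)\le\epsilon_j+\delta_{j,t}$ and
$\N(k_i)\le\epsilon_i'+\delta'_{i,t}$, where $\epsilon_j$, $\epsilon_i'$ are
summable sequences independent of $t$ and of the scale, and
$\sum_{j<J}\delta_{j,t}+\sum_{i\in\mathcal I_t}\delta'_{i,t}\to0$;

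\smallskip
(b) $\en{\int_0^t|r_t(\zeta_s)|ds}=o(a_t)$ and
$\en{\max_{n\le t}|\sum_{j<J}\varphi_j(\zeta_n)|}=o(a_t)$.

\smallskip\noindent
This suffices. Integrate \eqref{dec} and use \eqref{dyn}. Keep finitely many
$\varphi_j$ and $k_i$, chosen so that the other $\epsilon_j$, $\epsilon_i'$ have
a small sum. By (a), (b) and Theorem \ref{th-A1}, everything else contributes at
most $(\varepsilon+o(1))a_t$. Take $\varphi=-m\sum\varphi_j$ and
$k=k^\circ-m\sum k_i$, summed over the terms kept.

\step{Step 2.} \fbox{$d\ge3$}
Put $\varphi_j=0$ and write
$$
\be_e=\sum_{i<J}\big(A_e^{2^i}-A_e^{2^{i+1}}\big)+A_e^{2^J}.
$$
By Theorem \ref{th-A2}, the $i$th term is $\dv k_i$ with
$\N(k_i)\lesssim2^{-i(d-2)/2}$. By Theorem \ref{th-A1}, the last term satisfies
$t\|A_e^{2^J}\|_*\lesssim t^{1-d/2}\sqrt\beta=o(a_t)$. So (a) and (b) hold.

\step{Step 3.} \fbox{$d=2$} \underline{The generator on linear functions.}
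For a finitely supported $h$ on $\Z^2$, put $D_zh(x)=h(x+z)-h(x)$ and
$$
\mathscr Ah=\sum_zp(z)\big[(1-\rho)D_zh+D_{-z}h\big].
$$
We write $\|Dh\|_q=\max_{z\in\mathsf S}\|D_zh\|_q$. An allowed move $(x,x+z)$
with $x\ne0$ changes $F_h$ by $D_zh(x)$. An allowed move $(0,z)$ changes it by
\begin{equation}\label{tagjump}
\sum_{y\in\Z^2}D_{-z}h(y)\be_y-D_{-z}h(0).
\end{equation}
Insert the identities
\begin{gather*}
\eta_x(1-\eta_y)=\rho(1-\rho)+(1-\rho)\be_x-\rho\be_y-\be_x\be_y,\\
\be_0=1-\rho,\qquad \be_z^2=\rho(1-\rho)+(1-2\rho)\be_z.
\end{gather*}
The constants cancel, and we obtain
\begin{equation}\label{LF}
LF_h=F_{\mathscr Ah}+\mathcal R(h)-\mathcal Q(h),
\end{equation}
where
\begin{align*}
\mathcal R(h)&=\sum_zp(z)\Big[\big((1-\rho)D_zh(0)+\rho D_{-z}h(0)\big)\be_z
+(1-\rho)D_{-z}h(0)\,\be_{-z}\Big],\\
\mathcal Q(h)&=\sum_zp(z)\Big[\sum_{x\ne0,-z}D_zh(x)\,\be_x\be_{x+z}
+\sum_{x\ne0,z}D_{-z}h(x)\,\be_x\be_z\Big].
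\end{align*}
The coefficients of $\mathcal R(h)$ add up to $\mathscr Ah(0)$. Put
$F_w'=F_w+w(0)\be_e$. Then \eqref{LF} and Theorem \ref{th-A2} give
\begin{equation}\label{LF2}
F'_{\mathscr Ah}=LF_h+\mathcal Q(h)+\dv k,\qquad\N(k)\lesssim\|Dh\|_\infty.
\end{equation}

\step{Step 4. The corrector.}
The operator $\Pi=\mathrm{Id}+\mathscr A/(2-\rho)$ is the transition operator of
a random walk with bounded steps and mean $-\rho m/(2-\rho)\ne0$. Let $u_j$ be
the uniform probability on $\{0,\dots,2^j-1\}^2$. Put $R_j=(j+1)^3$,
$n_j=2^jR_j$, and
$$
\Pi_j=\frac1{n_j}\sum_{n<n_j}\Pi^n,\qquad
h_j=\frac1{(2-\rho)n_j}\sum_{n<n_j}\sum_{l<n}\Pi^l(u_j-u_{j+1}),\qquad
\varphi_j=F_{h_j}.
$$
Then $h_j$ is finitely supported, and
\begin{equation}\label{uj}
u_j-u_{j+1}=-\mathscr Ah_j+\Pi_j(u_j-u_{j+1}).
\end{equation}
The operator $\Pi$ commutes with $D_z$ and contracts each $\ell^q$. Also
$\|u_j\|_2=2^{-j}$, $\|Du_j\|_1\lesssim2^{-j}$ and
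$\|Du_j\|_\infty\lesssim4^{-j}$. Therefore
\begin{equation}\label{hj}
\|h_j\|_2+\|Dh_j\|_1\lesssim R_j,\qquad\|Dh_j\|_\infty\lesssim R_j2^{-j},\qquad
\|Dh_j\|_2\lesssim R_j2^{-j/2}.
\end{equation}

By Theorem \ref{th-A2}, $u_j-u_{j+1}$ is the lattice divergence of a flow
$\psi_j$, supported in a square of side $2^{j+1}$, with $|\psi_j|\lesssim2^{-j}$.
Since the walk has a drift, its expected number of visits to this square is
$\lesssim2^j$ from any starting point. Hence
$\|\Pi_j\psi_j\|_\infty\lesssim1/n_j$. Together with
$\|\Pi_j\psi_j\|_1\lesssim2^j$, this gives $\|\Pi_j\psi_j\|_2^2\lesssim1/R_j$.
Summing by parts and using Theorem \ref{th-A2}, we see that
$F'_{\Pi_j(u_j-u_{j+1})}$ is the divergence of a local form with
$\N\lesssim R_j^{-1/2}$.

Now $\be_e=F'_{u_0}$, so \eqref{uj}, \eqref{LF2} and \eqref{hj} yield
\begin{equation}\label{dec2}
\be_e=\sum_{j<J}\big[-L\varphi_j-\mathcal Q(h_j)+\dv k_j\big]+F'_{u_J},\qquad
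\N(k_j)\lesssim R_j^{-1/2}+R_j2^{-j}.
\end{equation}
By \eqref{tagjump}, \eqref{hj} and the second part of Theorem \ref{th-A3},
\begin{equation}\label{Nphi}
\N(\nabla\varphi_j)\lesssim R_j\big(2^{-j/4}+\theta\sqrt{\log t}\,\big).
\end{equation}

\step{Step 5. The quadratic term.}
The function $\mathcal Q(h_j)$ consists of boundedly many sums
$\sum_xw(x)\be_x\be_y$. In each of them $y=y(x)$, the sites $0,x,y$ are
distinct, and $w$ satisfies the bounds for $Dh_j$ in \eqref{hj}. For each $x$,
choose $x'\in x+\{0,1\}^2$ with $x'\ne0$ and $x'-y\notin2\Z^2$. Then every block
of $x'$ is disjoint from every block of $y$. Put $\ell=2^{\lfloor j/4\rfloor}$.
We make three replacements, all by Theorem \ref{th-A2}.

\smallskip
1) Replace $\be_x$ by $\be_{x'}$, and then by $A_{x'}^\ell$. The other factor
$\be_y$ is bounded. So the total change is $\dv k$ with
$$
|k_b|\lesssim\sum_{x:|x-b|\lesssim\ell}\frac{|w(x)|}{1+|x-b|}.
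$$
Young's inequality gives $\N(k)\lesssim\ell\|w\|_2\lesssim R_j2^{-j/4}$.

\smallskip
2) Replace $\be_y$ by $A_y^\ell$ in at most $j$ doublings. The other factor is
now $A_{x'}^\ell$. By Theorem \ref{th-A3},
\begin{equation}\label{block}
\|(A_{x'}^\ell)^\sharp\|_*\lesssim\ell^{-1/2}+\theta\sqrt{\log t}.
\end{equation}
Use the triangle inequality in $x$ and $\|w\|_1\lesssim R_j$. Each doubling then
produces a form with $\N\lesssim R_j(2^{-j/8}+\theta\sqrt{\log t})$.

\smallskip
3) For $\lfloor j/4\rfloor\le i<J$, double the two blocks from $2^i$ to
$2^{i+1}$, one after the other. By \eqref{block} for these block sizes, this
produces two forms with $\N\lesssim R_j(2^{-i/2}+\theta\sqrt{\log t})$.

\smallskip\noindent
What remains is $\sum_xw(x)A_{x'}^{2^J}A_y^{2^J}$, which we put into $r_t$.

\step{Step 6. Verification of (a) and (b).}
The terms without $\theta$ in \eqref{dec2}, \eqref{Nphi} and Step 5 are summable
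over all indices. The terms with $\theta$ number $\lesssim J^2$, and each is
$\lesssim J^3\theta\sqrt{\log t}$. Their sum is
$\lesssim\theta\log^{11/2}t$, which tends to zero by $\mathbf{(A)}$. This is (a).

By Theorem \ref{th-A1}, $\|F'_{u_J}\|_*$ and $\|A_y^{2^J}\|_*$ are
$\lesssim\sqrt\beta/t$. Hence
$$
\en{\textstyle\int_0^t|r_t(\zeta_s)|ds}\lesssim\sqrt\beta+J^4\beta/t=o(a_t).
$$
By the same theorem and \eqref{hj},
$$
\en{\textstyle\max_{n\le t}|\sum_{j<J}\varphi_j(\zeta_n)|}
\lesssim J^4\sqrt{\beta+\log t}=o(a_t).
$$
This is (b). \qed

\medskip
Taking $a_t=\sqrt t$ in Theorem \ref{th-red} and using \eqref{fb}, we record for
later use that
\begin{equation}\label{tight}
E|X_t-vt|\lesssim\sqrt t,\qquad t\ge1.
\end{equation}

\subsection{The proof of Theorem \ref{th-fd}}

Replacing $p$ by $p^*$ changes neither $\dv$ nor $\|\cdot\|$. So we may prove the
theorem with $L^*$ in place of $L$. Let $\mathscr K$ be the space of local forms
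$k$ such that $\dv k=L^*u$ for some local $u$. We must show that $\mathscr K$ is
dense in the Hilbert space of forms of finite norm. Let $\omega$ be orthogonal
to $\mathscr K$. We show that $\omega=0$.

\step{Step 1. A potential for $\omega$.}
Take a finite word of moves with composition $T$, and a local function $F$ which
vanishes unless these moves are successively allowed. Let $\omega(T)$ be the sum
of the values of $\omega$ along the word. The moves preserve $\nu$, so there is a
local form $k$ with $\langle\omega',k\rangle=E[F\omega'(T)]$ for every form
$\omega'$ of finite norm. The choice $\omega'=\nabla f$ identifies $\dv k$. We get
the following rule for finitely many pairs $(F_i,T_i)$ and a local $u$:
\begin{equation}\label{rule}
\begin{gathered}
\text{if }\ \sum_iE[F_i(f\circ T_i-f)]=E[fL^*u]\ \text{ for all local }f,\\
\text{then }\ \sum_iE[F_i\,\omega(T_i)]=0.
\end{gathered}
\end{equation}
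Words may contain edge swaps, since an edge swap is either a move or the
identity, according to the values of two coordinates.

Now pass to the fixed frame. A \emph{state} is a pair $(x,\eta)$ with
$\eta\in\{0,1\}^{\Z^d}$ and a tagged particle at $x$. To each allowed jump of
any particle, assign the value of $\omega$ in the configuration seen from $x$. If
a word brings the state back to itself, then $T$ is the identity on a cylinder
set. By \eqref{rule} with $u=0$, $\omega(T)=0$ almost surely on that set. There
are countably many words. Hence, for almost every $\eta$, these values are the
increments of a function $\Phi$ on the states reachable from $(x,\eta)$. Only
differences of $\Phi$ will be used.

For $e\in\mathsf S$ and $y\ne0,e$,
\begin{equation}\label{hole}
\tau_e=\sigma_{y-e,-e}\circ\tau_e\circ\sigma_{y,e}.
\end{equation}
When $\eta_y=0$, the middle factor on the right is an allowed move. Vacant sites
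exist almost surely, so by \eqref{swap} and \eqref{hole} any finite permutation
of the sites, with the tag carried along, can be realized by moves. We may
therefore define
$$
G(x,y,\eta)=\Phi(y,\eta)-\Phi(x,\eta)\quad(\eta_x=\eta_y=1),
$$
and, for $\eta\in\Omega$,
$$
G_z(\eta)=\Phi(z,\eta^{0z})-\Phi(0,\eta).
$$
If $\eta_z=1$, then $G_z(\eta)=G(0,z,\eta)$.

\step{Step 2. Sublinearity.}
We claim that
\begin{equation}\label{sub}
\gamma(z):=E|G_z|<\infty,\qquad\gamma(z)=o(|z|)\quad\text{as }|z|\to\infty.
\end{equation}
Consider a product of $n$ edge swaps in which each edge occurs at most twice. By
the Cauchy--Schwarz inequality, it changes $\Phi$ by $\lesssim\sqrt n$ in
$L^2(\nu)$. Split $\Omega$ according to the first $n\ge2$ with $\eta_{ne}=0$, and
use \eqref{hole} with $y=ne$. This gives
$\gamma(e)\lesssim\sum_n\rho^{n/2}\sqrt n<\infty$ for $e\in\mathsf S$.

The map $\sigma_{y,y-e}\circ\tau_e$ preserves $\nu$ and the set $\{\eta_y=0\}$,
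and on this set it is given by a word. By \eqref{rule} with $u=0$, the quantity
$|E[(1-\eta_y)G_e]|$ is at most the $L^2$ norm of the increment of $\Phi$ under
the edge swap $\sigma_{y,y-e}$. As $|y|\to\infty$, this norm tends to zero, while
$E[(1-\eta_y)G_e]\to(1-\rho)EG_e$. Thus $EG_e=0$.

The map $\tau_e$ permutes the nonzero coordinates with infinite orbits, so it is
ergodic. Hence $\sum_{i<n}G_e\circ\tau_e^i=o(n)$ in $L^1$. The maps $\tau_e^n$ and
$\tau_{ne}$ differ by $n-1$ swaps of distinct edges, so $\gamma(ne)=o(n)$.
Finally, for nonzero $z,z',z+z'$, the maps $\tau_{z'}\circ\tau_z$ and
$\tau_{z+z'}$ differ by a transposition of two sites at distance $|z|$. So
$$
\gamma(z+z')\le\gamma(z)+\gamma(z')+C\sqrt{|z|}.
$$
Every $z$ is a sum $\sum_{e\in\mathsf S}n_ee$ with integers
$0\le n_e\lesssim|z|$, and \eqref{sub} follows.

\step{Step 3. $G$ is harmonic for two tagged particles.}
Consider states with one tag, $(x,\eta)$, and with two distinct tags,
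$(x,y,\eta)$. In both cases let $\mathfrak m$ be the product of counting measure
and the Bernoulli measure of density $\rho$, restricted to these states. Let
$P_s$, $P_s^*$ be the semigroups of the process with two tags for $p$, $p^*$.
They are adjoint with respect to $\mathfrak m$. We show that $P_tG=G$ almost
everywhere.

Let $\Lambda_n=[-n,n]^d\cap\Z^d$. Let $\mathscr L_n$ generate the exclusion
process in $\Lambda_n$ with periodic boundary conditions, the outside being
frozen and the tags lying in $\Lambda_n$. Its adjoint $\mathscr L_n^*$ is built
from $p^*$. Call a function of the state \emph{inner} if it depends on $\eta$
only through $\Lambda_{n/2}$ and vanishes unless the tags lie in
$\Lambda_{n/2}$. For large $n$ and inner $u(x,\eta)$,
\begin{equation}\label{harm1}
\int u\,\mathscr L_n\Phi\,d\mathfrak m=0.
\end{equation}
Indeed, a jump across the periodic boundary is then a transposition of untagged
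sites. So by \eqref{swap}, the integral is a finite sum
$\sum_iE[F_i\omega(T_i)]$. Replacing $\omega$ by $\nabla f$ means replacing $\Phi$
by $\hat f(x,\eta)=f(\eta(x+\cdot))$, and
$$
\int u\,\mathscr L_n\hat f\,d\mathfrak m
=\int\hat f\,\mathscr L_n^*u\,d\mathfrak m=\rho\,E[fL^*\bar u],\qquad
\bar u(\eta)=\sum_xu\big(x,\eta(\cdot-x)\big).
$$
The last equality holds because $\mathscr L_n^*$ acts on inner functions as the
infinite volume generator does. Thus \eqref{rule} gives \eqref{harm1}.

When both tags are in $\Lambda_{n/2}$, we have
$\mathscr L_nG(x,y,\eta)=\mathscr L_n\Phi(y,\eta)-\mathscr L_n\Phi(x,\eta)$.
Summing an inner function $g(x,y,\eta)$ over the position of one tag gives an
inner function of the other. So \eqref{harm1} implies
\begin{equation}\label{harm2}
\int g\,\mathscr L_nG\,d\mathfrak m=0\qquad\text{for inner }g.
\end{equation}

Fix $t$ and a function $g_0$ that is inner for some $n_0$. Put
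$g_{n,s}=e^{s\mathscr L_n^*}g_0$. Realize the dynamics by independent Poisson
clocks on the directed edges. Outside an event of probability $\lesssim e^{-n}$,
no chain of successive rings during $[0,t]$ links $\Lambda_{n_0}$ to the
complement of $\Lambda_{n/2}$. Hence, uniformly in $s\le t$, $g_{n,s}$ is within
$Ce^{-n}$ of an inner function. By \eqref{sub}, the integral of $|\mathscr L_nG|$
over the states with tags in $\Lambda_n$ grows at most polynomially in $n$. So
\eqref{harm2} gives
$$
\int G\,(g_{n,t}-g_0)\,d\mathfrak m
=\int_0^t\!\!\int g_{n,s}\,\mathscr L_nG\,d\mathfrak m\,ds\longrightarrow0.
$$
Moreover $g_{n,t}\to P_t^*g_0$ pointwise. The number of jumps of each tag is
dominated by a Poisson variable, so
\begin{equation}\label{dom}
|g_{n,t}(x,y,\eta)|+|P_t^*g_0(x,y,\eta)|\lesssim e^{-|x|-|y|}.
\end{equation}
By \eqref{sub} and dominated convergence,
$\int G\,P_t^*g_0\,d\mathfrak m=\int G\,g_0\,d\mathfrak m$. The same bound shows
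that $P_t|G|$ is integrable over the states with any given tag positions. Hence
$P_tG=G$.

\step{Step 4. The martingale of $G$.}
Let $\xi_s$ be the configuration in the fixed frame under $P$. If $\xi_0(y)=1$,
let $X_s^y$ be the position of the particle that started at $y$, and let
$M^{\omega,y}$ be the martingale $M^\omega$ for the environment seen from this
particle. Conditioning on one more occupied site changes expectations of
nonnegative variables by a factor at most $1/\rho$. So
$E[\xi_0(y)(M_t^{\omega,y})^2]\lesssim t$ uniformly in $y$.

Fix $y\ne0$, work on $\{\xi_0(y)=1\}$, and put $Z_s=(X_s^0,X_s^y,\xi_s)$. We
claim that almost surely
\begin{equation}\label{rep}
G(Z_t)-G(Z_0)=M_t^{\omega,y}-M_t^{\omega,0}.
\end{equation}
For a directed edge $\mathsf b$, let $N^{\mathsf b}$ be its clock,
$p_{\mathsf b}$ its rate, $\widetilde N^{\mathsf b}$ the compensated clock, and
$T_{\mathsf b}$ the effect of a ring on the state. The right side of \eqref{rep}
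is
$$
\sum_{\mathsf b}\int_0^t\big[G(T_{\mathsf b}Z_{s-})-G(Z_{s-})\big]\,
d\widetilde N_s^{\mathsf b}.
$$
Let $K$ be bounded and predictable. The Mecke formula for $N^{\mathsf b}$, the
Markov property and Step 3 give
\begin{align*}
E\Big[G(Z_t)\int_0^tK_s\,d\widetilde N_s^{\mathsf b}\Big]
&=p_{\mathsf b}\int_0^tE\big[K_s\big(P_{t-s}G(T_{\mathsf b}Z_s)
-P_{t-s}G(Z_s)\big)\big]ds\\
&=p_{\mathsf b}\int_0^tE\big[K_s\big(G(T_{\mathsf b}Z_s)-G(Z_s)\big)\big]ds.
\end{align*}
All terms are integrable by \eqref{sub}. Indeed, as in \eqref{dom}, the laws of
$Z_s$ and $T_{\mathsf b}Z_s$ have $\mathfrak m$-densities that decay
exponentially in the tag positions, also after one more ring is inserted.

So the difference of the two sides of \eqref{rep} is integrable and orthogonal to
every such stochastic integral. By Step 3, it is also orthogonal to bounded
functions of $\xi_0$. Now consider the variables
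$F(\xi_0)\exp(-\sum_{\mathsf b}\int_0^th_{\mathsf b}\,dN^{\mathsf b})$, where $F$
is bounded, the sum is finite, and the $h_{\mathsf b}\ge0$ are bounded and
deterministic. Each is a finite sum of variables of the two kinds just
considered. They form a multiplicative class generating the $\sigma$-field of the
construction up to time $t$. This proves \eqref{rep}.

\step{Step 5. Conclusion.}
Fix $\delta>0$ and $R\ge1$. Put $\ell=R\sqrt t$, $B=\Lambda_\ell\setminus\{0\}$,
and $\Delta_y=\xi_0(y)(M_t^{\omega,y}-M_t^{\omega,0})$. We first show that
\begin{equation}\label{small}
\varlimsup_{t\to\infty}\frac1{|B|}\sum_{y\in B}
P\big(|\Delta_y|>2\delta\sqrt t\big)\le\frac CR.
\end{equation}
We use \eqref{rep}, with the events below restricted to $\{\xi_0(y)=1\}$. By
\eqref{sub}, $P(|G(Z_0)|>\delta\sqrt t)\to0$ uniformly in $y\in B$. By
\eqref{tight}, the probability that $X_t^y-X_t^0\notin\Lambda_{3\ell}$ is at most
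$C/R$. Finally, $G(Z_t)=G_z(\zeta_t)$ with $z=X_t^y-X_t^0$, and different $y$ give
different $z$. Since $\zeta_t$ has law $\nu$,
$$
\sum_{y\in B}P\big(X_t^y-X_t^0\in\Lambda_{3\ell},\ |G(Z_t)|>\delta\sqrt t\big)
\le\sum_{z\in\Lambda_{3\ell}}\frac{\gamma(z)}{\delta\sqrt t}=o(|B|).
$$
This proves \eqref{small}.

Let $k$ be any local form. Then $\|M_t^k\|_{L^4}\lesssim\sqrt t$ and
$\|\Delta_y\|_{L^2}\lesssim\sqrt t$. By \eqref{small} and H\"older's inequality,
\begin{equation}\label{cov1}
\varlimsup_{t\to\infty}\frac1{t|B|}\sum_{y\in B}E|\Delta_yM_t^k|
\le C(\delta+R^{-1/4}),
\end{equation}
with $C$ independent of $\delta$ and $R$.

We compute the same covariances through brackets. The variable
$\langle M^{\omega,0},M^k\rangle_t/t$ has mean $\langle\omega,k\rangle$ and is
bounded in $L^2$. Also $|B|^{-1}\sum_{y\in B}\xi_0(y)\to\rho$ in $L^2$. So
$$
\sum_{y\in B}E\big[\xi_0(y)M_t^{\omega,0}M_t^k\big]
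=t|B|\big(\rho\langle\omega,k\rangle+o(1)\big).
$$
Only jumps within a fixed distance of $X_s^0$ contribute to
$\langle M^{\omega,y},M^k\rangle$. Sum the squares of the values that $\omega$
gives to these jumps, as seen from each of the other particles. At a fixed time,
this sum has expectation $\lesssim\|\omega\|^2$ by translation invariance,
because each move $b$ arises for boundedly many relative positions. By the
Cauchy--Schwarz inequality,
$$
\Big|\sum_{y\in B}E\big[\xi_0(y)M_t^{\omega,y}M_t^k\big]\Big|
\lesssim t\,|B|^{1/2}=o(t|B|).
$$
Comparing with \eqref{cov1}, we get
$\rho|\langle\omega,k\rangle|\le C(\delta+R^{-1/4})$. Hence
$\langle\omega,k\rangle=0$. Local forms are dense, so $\omega=0$. \qed

\section{Examples of application}\label{sec-5}

Let $m\ne0$ be known and $\rho$ unknown. A single trajectory gives the estimate
$$
\widehat\rho_t=1-\frac{m\cdot X_t}{t|m|^2}.
$$
By Theorem \ref{th-mdp}, for $\frac12<\kappa<1$ and $\delta>0$,
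$$
\lim_{t\to\infty}\frac1{t^{2\kappa-1}}
\log P\big(t^{1-\kappa}|\widehat\rho_t-\rho|>\delta\big)
=-\frac{\delta^2|m|^4}{2\,m\cdot\Sigma m}.
$$

The slow scale $a_t=\sqrt{t\log\log t}$ gives the law of the iterated logarithm.
For any $p$ and $\lambda\in\R^d$, almost surely
$$
\varlimsup_{t\to\infty}\frac{\lambda\cdot(X_t-vt)}{\sqrt{2t\log\log t}}
=\sqrt{\lambda\cdot\Sigma\lambda}.
$$
To see this, apply the first part of Theorem \ref{th-A1}, with $K=2$, to the
variables in (i) and (ii) of Theorem \ref{th-crit}. The exceptional
probabilities are at most $(\log t)^{-2}$, which is summable along $t=2^n$.
Hence, almost surely, $\varlimsup|X_t-vt-M_t^{g^\varepsilon}|/a_t\le8\varepsilon$
and $\langle M^{g^\varepsilon}\rangle_t/t\to\Sigma_\varepsilon$. Now use the law
of the iterated logarithm for martingales with bounded jumps \cite{Le}, and let
$\varepsilon\to0$.

\appendix
\section{Exponential estimates for martingales and block averages}\label{sec-A}

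For $y\ne0$ and $\ell\in\{1,2,4,\dots\}$, define the block
$$
B_y^\ell=\{y+2(\iota_1n_1,\dots,\iota_dn_d):\ 0\le n_i<\ell\},
$$
where $\iota_i=1$ if $y_i\ge0$ and $\iota_i=-1$ otherwise. It lies in $y+2\Z^d$
and misses the origin. Let $A_y^\ell$ be the average of $\be_x$ over $B_y^\ell$,
so that $A_y^1=\be_y$.

Let $F^\sharp(\eta)$ be the maximum of $|F|$ over the configurations obtained
from $\eta$ by at most $C_0$ transpositions of nonzero sites. Here $C_0$ is a
large constant, fixed according to the range $r$ below. Note that
$F_w^\sharp\le|F_w|+2C_0\|w\|_\infty$.

\begin{theorem}\label{th-A1}
The following hold, with absolute constants, for $t\ge2$ and $\beta\ge1$.

{\rm1)} $P(|Y|>K\en Y)\le e^{-K\beta}$ for all $K\ge1$.

{\rm2)} For every local form $k$,
$$
\en{\sup\nolimits_{s\le t}|M_s^k|}
+\en{\textstyle\sup_{s\le t}|\int_0^s\dv k(\zeta_r)dr|}\lesssim a_t\,\N(k).
$$

{\rm3)} For every finitely supported $w$,
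$$
\|F_w\|_*\lesssim\|w\|_2\sqrt\beta,\qquad
\en{\max\nolimits_{n\le t}|F_w(\zeta_n)|}\lesssim\|w\|_2\sqrt{\beta+\log t}.
$$
\end{theorem}

\begin{theorem}\label{th-A2}
{\rm1)} Fix $r$. Let $x,y\ne0$ with $|x-y|\le r$, and let $F$ be local with
$F\circ\sigma_{xy}=F$. Then $(\eta_x-\eta_y)F=\dv k$ for a local form $k$ which
is supported within a bounded distance of $x$ and satisfies
$|k_b|\lesssim F^\sharp$.

{\rm2)} The difference of the uniform probabilities on $\{0,\dots,\ell-1\}^d$ and
$\{0,\dots,2\ell-1\}^d$ is the lattice divergence of a nearest neighbour flow in
the larger cube, bounded by $\ell^{1-d}$.

{\rm3)} If a local $F$ does not depend on the sites of $B_y^{2\ell}$, then
$(A_y^\ell-A_y^{2\ell})F=\dv k$, where $k$ is local and
$$
|k_b|\lesssim\ell^{1-d}F^\sharp\,\mathbf1\{|b-y|\lesssim\ell\}.
$$
\end{theorem}

\begin{theorem}\label{th-A3}
Let the scale be admissible.

{\rm1)} If $f$ is local and $Ef=0$, then
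$\en{\sup_{s\le t}|\int_0^sf(\zeta_r)dr|}=o(t)$.

{\rm2)} Let $d=2$, and let $w$ be finitely supported with $\|w\|_1\le1$ and
$\|w\|_\infty\le\delta\le1$. Then, uniformly in $w$ and $\delta$,
$$
\|F_w\|_*\lesssim\delta^{1/4}+\theta\sqrt{\log t}.
$$
\end{theorem}

\medskip\noindent{\it The proof of Theorem \ref{th-A1}.}
1) Suppose that $A=\{|Y|>K\en Y\}$ has probability greater than $e^{-K\beta}$.
By convexity, the measure $K^{-1}P(\cdot|A)+(1-K^{-1})P$ has entropy at most
$\beta$. Under it, $|Y|$ has mean greater than $\en Y$, which is a contradiction.

2) We use the entropy inequality
\begin{equation}\label{ent}
\widetilde EY\le\beta+\log Ee^Y\qquad\text{if }H(\widetilde P\,|\,P)\le\beta.
\end{equation}
Let $\lambda=\theta/\N(k)$, so that $\lambda|k_b|\le1$. Since $e^x-1-x\le x^2$ for
$|x|\le1$, the processes
$$
\exp\Big(\pm\lambda M_s^k-\lambda^2\int_0^s\sum_bk_b^2(\zeta_r)dr\Big)
$$
are supermartingales. Let $Y_\pm\ge0$ be the suprema of their logarithms over
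$s\le t$. Doob's inequality gives $P(Y_\pm>x)\le e^{-x}$, so
$\en{Y_\pm}\le4\beta$ by \eqref{ent}. Therefore
$$
\en{\sup\nolimits_{s\le t}|M_s^k|}\le8\beta/\lambda+\lambda t\,\N(k)^2
=9a_t\,\N(k).
$$
The same holds for $\widehat M^k$, and \eqref{fb} gives the bound for $\dv k$.

3) By Hoeffding's lemma, $E\exp(F_w^2/\|w\|_2^2)\le\sqrt2$. Apply \eqref{ent} at
each fixed time, and then to the maximum over integer times. \qed

\medskip\noindent{\it The proof of Theorem \ref{th-A2}.}
1) Let $\sigma$ be the swap of the edge $\{x_1,x_2\}$, and let $F'$ be local. Put
$k_b=\chi_b(F'-F'\circ\sigma)/s_b$ for $b=(x_1,x_2)$ and $b=(x_2,x_1)$, and
$k_b=0$ otherwise. This is a form, and $\dv k=F'-F'\circ\sigma$. Now
$(\eta_x-\eta_y)F=F'-F'\circ\sigma_{xy}$ with $F'=\eta_xF$. Telescope this
difference along the product \eqref{swap}.

2) Change the factors of the product measure one at a time. At each change, take
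as the flow the partial sums of the difference along the coordinate concerned.

3) Transfer the flow of 2) to $B_y^{2\ell}$, and apply 1) to each pair of sites
at distance two. \qed

\medskip\noindent{\it The proof of Theorem \ref{th-A3}.}
1) It suffices to treat $f=\be_xF$, where $F$ is local and does not depend on
$\eta_x$. Choose $y$ so far away that $F$ depends on no site of the blocks of
$y$. By Theorem \ref{th-A2},
$$
f=A_y^{2^J}F+\dv k,\qquad
|k_b|\lesssim(1+|b-y|)^{1-d}\,\mathbf1\{|b-y|\lesssim t\}.
$$
So $\N(k)\lesssim\sqrt{\log t}$ if $d=2$, and $\N(k)\lesssim1$ if $d\ge3$. By
Theorem \ref{th-A1} and $\mathbf{(A)}$, both terms contribute $o(t)$.

2) Write $F=F_w$ and $\mu=\|F\|_*<\infty$. Summing the flows of Theorem
\ref{th-A2} over the scales gives
\begin{equation}\label{flow}
F=\sum_{y\ne0}w(y)A_y^{2^J}+\sum_{x,x'}\Psi(x,x')(\eta_x-\eta_{x'}).
\end{equation}
The second sum is over pairs of nonzero sites at distance two, and
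$$
|\Psi(x,x')|\lesssim\sum_{y:|x-y|\lesssim t}\frac{|w(y)|}{1+|x-y|}.
$$
Hence $\|\Psi\|_2\lesssim\sqrt{\log t}$. Splitting the sum at
$|x-y|=\delta^{-1/2}$, we also get $\|\Psi\|_\infty\lesssim\delta^{1/2}$.

Multiply \eqref{flow} by $F$ and use
$$
(\eta_x-\eta_{x'})F=(\eta_x-\eta_{x'})\frac{F+F\circ\sigma_{xx'}}2
+\frac12(\eta_x-\eta_{x'})^2\big(w(x)-w(x')\big).
$$
By Theorem \ref{th-A2}, the first terms on the right add up to $\dv k$ with
$\N(k)\lesssim\sqrt{\log t}\,(\mu+\delta)+\theta$. The second terms add up to at
most $C\|\Psi\|_\infty\|w\|_1\lesssim\delta^{1/2}$. Also
$\|A_y^{2^J}\|_*\lesssim\sqrt\beta/t\le\theta$. Integrating in time and applying
Theorem \ref{th-A1}, we find
$$
\mu^2\lesssim\theta\sqrt{\log t}\,(\mu+\delta)+\theta^2+\delta^{1/2}+\theta\mu.
$$
Since $\theta\sqrt{\log t}\to0$, the claim follows. \qed

\end{document}
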